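\documentclass[reqno]{amsart}
\usepackage[a4paper,hmargin=2.45cm,height=9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\M}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}

\title{Optimality of the $E_8$ and Leech bundles among cylinder packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the largest density of a packing of $\R^{n+k}$ by congruent
cylinders $B^n\times\R^k$, placed in arbitrary directions, for $n=8,24$ and
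every $k\ge1$. It is attained by parallel cylinders over the $E_8$ or Leech
lattice, and by no other periodic packing. The same bundles minimize all
completely monotone pair energies among systems of $k$-planes. In $\R^9$ the
density bound remains exact for tubes whose axes have small curvature. The
proof lifts a Cohn--Elkies function from the cross-section to the ambient
space, keeping its radial Fourier profile, as Reggiani did for lamellae. In
particular, the linear programming bound for sphere packings in $\R^n$ holds
for cylinder packings, for all $n$ and $k$.
\end{abstract}

\maketitle

\subsection*{AI usage statement}
This paper was written by an AI model and has not been checked by a human
reader. The new arguments use no computer calculation.

\section{Introduction}

Long rods are expected to pack most densely when they are all parallel. The
constraint that they do not overlap prefers no direction, so such an alignment
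has to be forced by the density alone.

The basic model is the cylinder $B^n\times\R^k\subset\R^{n+k}$, where $B^n$ is
a Euclidean ball. A packing by parallel cylinders is a sphere packing of
$\R^n$ multiplied by $\R^k$. Hence the optimal density $\Delta_{n,k}$ of
congruent cylinders is at least the sphere packing density $\Delta_n$, and the
cylinder packing problem asks whether
\begin{equation}\label{eq:problem}
 \Delta_{n,k}=\Delta_n .
\end{equation}
A general packing has no common cross-section. One can still cut it by an
$n$-plane and obtain a sphere packing, but the cut undercounts every oblique
cylinder, and the resulting bound is not sharp.

\subsection{Overview of the literature}

A.~Bezdek and W.~Kuperberg \cite{BK90} proved \eqref{eq:problem} for circular
cylinders in $\R^3$, by estimating the area of each normal slice of a Voronoi
cell. W.~Kusner \cite{Kus16} extended their theorem to $n=2$ and all $k$, and
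obtained asymptotically sharp bounds for long finite cylinders in $\R^3$
\cite{Kus14}. For cross-sections that are not round, tilting can increase the
density \cite{BK91}. For $n\ge3$ there are non-sharp bounds of Blichfeldt type
\cite{FTK93}, but to our knowledge no value of $\Delta_{n,k}$ with $k\ge1$ was
known. Packings of $\R^3$ with no two cylinders parallel are constructed in
\cite{Kup90,IL18,Eli23}.

For curved axes, R.~Kusner \cite{Kus02} conjectured that the hexagonal density
still bounds the density of thick links in $\R^3$. Curved bundles with perfect
hexagonal order are described in \cite{Sta06}. We know of no earlier sharp
bound, in any dimension at least three, that covers all axes with curvature
below a fixed positive constant.

The linear programming bound for sphere packings is due to Cohn and Elkies
\cite{CE03}. Viazovska \cite{V17} showed that it is sharp in $\R^8$, and Cohn,
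Kumar, Miller, Radchenko and Viazovska \cite{CKMRV17} did so in $\R^{24}$.
Stability is studied in \cite{BRR24}. The version for energies \cite{CK07} is
sharp in the same dimensions \cite{CKMRV22}. Salmon \cite{Sal26} has adapted
the method to sphere packings with a prescribed translation symmetry. All these
results concern configurations of points.

Our starting point is Reggiani's proof \cite{Reg26} that lamellae minimize the
Ohta--Kawasaki energy. There a sharp one-dimensional certificate is lifted to a
radial kernel on $\R^d$ with the same Fourier profile (see also \cite{GT13}).
Flat layers interact only through a marginal of this kernel, which is the
original certificate. The energy excess becomes a geometric defect plus a
spectral defect, and the first one forces the layers to be parallel.

\subsection{Overview of the results and proof strategy}

We apply this lift to the Cohn--Elkies functions and prove \eqref{eq:problem}
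for $n=8,24$ and all $k$ (Theorem~\ref{thm:packing}). We then describe the
optimal packings (Theorem~\ref{thm:equality}) and prove universal optimality
among systems of planes (Theorem~\ref{thm:energy}). In \cite{Reg26} the lifted
kernel must retain some positivity, which limits the dimension. Ours loses its
sign at once, but regains it when integrated over an axis of any direction.
For this reason $k$ is unrestricted.

A curved axis does not restore the sign, and the lift then leaves an error.
In $\R^9$ we remove this error completely for small curvature
(Theorem~\ref{thm:curved}). We use the lifted certificate near the places where
the packing does not resemble the $E_8$ bundle, and Voronoi slices as in
\cite{BK90} elsewhere. The division into defects and nearly rigid regions is
familiar from crystallization proofs such as \cite{The06}.

\section{Notations and preliminaries}

\noindent\emph{Geometric notation.}
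Throughout, $d=n+k$. We write $B_r(z)$ for an open ball in $\R^d$ and
$\omega_n$ for the volume of the unit ball $B^n\subset\R^n$. A \emph{flat} is
an affine $k$-plane. Two sets are \emph{$\eps$-close in a ball} if each point
of either set in that ball is within distance $\eps$ of the other set.

\noindent\emph{Fourier conventions.}
We set $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\dd x$. A radial function
and its profile have the same name. All radial functions below are real.

\noindent\emph{Means.}
A signed measure $m$ on $\R^d$ is \emph{translation bounded} if
$\sup_z|m|(B_1(z))<\infty$. Bounded functions are regarded as such measures.
A \emph{mean} is a functional
\[
 \M(m)=\lim_j\frac{m(B^{(j)})}{|B^{(j)}|},
\]
where the $B^{(j)}$ are balls with radii tending to infinity and the limit is
taken along a free ultrafilter. Means are linear and positive.

\begin{lemma}[Mass transport]\label{lem:mean}
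Let $T$ be a signed measure on $\R^d\times\R^d$ with
$|T|(B_1(x)\times B_1(y))\le C(1+|x-y|)^{-d-2}$. Then its two marginals have
the same mean. In particular, for a radial Schwartz function $K$ and a
translation bounded $m$,
\[
 \M(K*m)=\widehat K(0)\M(m),\qquad \M\bigl((K*m)^2\bigr)=\M\bigl((K*K*m)\,m\bigr).
\]
If $\widehat K\ge0$, then $\M((K*m)\,m)\ge0$.
\end{lemma}

\begin{proof}
For a ball $B$ of radius $R$ we have
$|T|(B\times B^c)+|T|(B^c\times B)=O(R^{d-1})$, which gives the first
assertion. The two identities follow by taking
$\dd T=K(x-y)\dd m(x)\dd m'(y)$ with $m'=1$ and $m'=K*m$. With $m'=m$, the same
estimate gives
$\int_BK*m\dd m=\int\widehat K\,|\widehat{\one_Bm}|^2\dd\xi+O(R^{d-1})$.
\end{proof}

\section{Main results}

\subsection{The densities and the admissible classes}
A \emph{cylinder packing} is a family of congruent copies of $B^n\times\R^k$
with disjoint interiors. Equivalently, after scaling, it is a family of flats,
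the \emph{axes}, at mutual distances at least $r_0$, with cylinders of radius
$r_0/2$. The \emph{upper density} of a packing with union $A$ is
\[
 \limsup_{R\to\infty}\ \sup_z\frac{|A\cap B_R(z)|}{|B_R(z)|}.
\]
Let $\Delta_{n,k}$ be its supremum over cylinder packings. Define
$\Delta_{n,k}(\ell)$ in the same way for congruent copies of
$B^n\times[0,\ell]^k$.

A radial Schwartz function $f$ on $\R^n$ is \emph{admissible} for $r_0$ if
$\widehat f\ge0$, $\widehat f(0)>0$, and $f(r)\le0$ for $r\ge r_0$. The
Cohn--Elkies bound is
\[
 \Delta_n^{\rm LP}:=\inf_{f\text{ admissible}}\ \omega_n(r_0/2)^n\,f(0)/\widehat f(0).
\]
Let $\Lambda_8$ and $\Lambda_{24}$ be the $E_8$ and Leech lattices, with
covolume one. For $n=8$ and $n=24$ we always take $r_0$ to be their minimal
distance, $\sqrt2$ and $2$ respectively. A \emph{bundle} is a congruent copy of
$\Lambda_n\times\R^k$.

\subsection{Straight and curved axes}

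\begin{theorem}[Sharp density bound]\label{thm:packing}
For all $n,k\ge1$ we have $\Delta_n\le\Delta_{n,k}\le\Delta_n^{\rm LP}$. In
particular,
\[
 \Delta_{8,k}=\frac{\pi^4}{384},\qquad \Delta_{24,k}=\frac{\pi^{12}}{12!}
 \qquad\text{for every }k\ge1 .
\]
For $n=8,24$ we also have $\Delta_n\le\Delta_{n,k}(\ell)\le\Delta_n+C_k/\ell$.
\end{theorem}

\begin{theorem}[Equality cases]\label{thm:equality}
Let $n\in\{8,24\}$ and $k\ge1$. A periodic cylinder packing has density
$\Delta_n$ if and only if its axes form a bundle.

More generally, suppose that the density of a cylinder packing in balls
$B^{(j)}$, with radii tending to infinity, converges to $\Delta_n$. Fix
$r,\eps>0$. Then, for all $z\in B^{(j)}$ outside a set of volume
$o(|B^{(j)}|)$, the union of the axes is $\eps$-close in $B_r(z)$ to some
bundle.
\end{theorem}

For a family $\LL$ of distinct flats, which may intersect, put
$\mu_\LL:=\sum_{L\in\LL}\HH^k\llcorner L$. For a potential $p\ge0$, its energy
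is
\[
 E_p(\LL):=\liminf_{R\to\infty}\frac1{\mu_\LL(B_R(0))}\sum_{L\ne L'}
 \int_{L\cap B_R(0)}\int_{L'\cap B_R(0)}p(|x-y|)\dd\HH^k(y)\dd\HH^k(x).
\]

\begin{theorem}[Universal optimality]\label{thm:energy}
Let $n\in\{8,24\}$ and $k\ge1$. Suppose that $\mu_\LL$ is translation bounded
and that $\mu_\LL(B_R(0))/|B_R(0)|\to\rho>0$. If $p(r)$ is a completely
monotone function of $r^2$, then
\[
 E_p(\LL)\ge E_p\bigl(\rho^{-1/n}\Lambda_n\times\R^k\bigr).
\]
\end{theorem}

\begin{theorem}[Curved tubes]\label{thm:curved}
There is $\kappa_0>0$ with the following property. Let $\Gamma\subset\R^9$ be a
closed set which is a $C^2$ one-dimensional submanifold without boundary, with
curvature at most $\kappa_0$. Suppose that its open normal discs of radius one
are pairwise disjoint. Then their union has upper density at most $\pi^4/384$.
\end{theorem}

\begin{remark}
By \cite{CZ14}, Theorem~\ref{thm:packing} gives
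$\Delta_{n,k}\le2^{-(0.599+o(1))n}$ uniformly in $k$. Any other upper bound for
$\Delta_n^{\rm LP}$ transfers in the same way. We do not decide
\eqref{eq:problem} when the linear programming bound is not sharp. The constant
$\kappa_0$ is not explicit, and Theorem~\ref{thm:curved} does not address the
three-dimensional conjecture of \cite{Kus02}.
\end{remark}

\subsection{Ideas of the proof}
Let $f$ be admissible, and let $F$ be the radial function on $\R^d$ with the
same Fourier profile. The $F$-potential of a flat $L$ is $f(\dist(\cdot,L))$.
So if $\mu$ is the volume measure on the axes of a packing, then
$F*\mu\le f(0)$ on every axis. If $\mu$ has density $\rho$, the condition
$\widehat F\ge0$ makes the average of $F*\mu$ over the axes at least
$\rho\widehat f(0)$. This is the density bound. In the equality case, the
distance from a point of one axis to another axis stays in the discrete zero
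set of $f$, and the two axes must be parallel.

For curved axes close to a bundle, a Voronoi slice gains volume linearly in the
gaps between the tubes. It loses volume quadratically in their relative slopes.
Slopes that open no gap to first order form a twist $\Omega$. A twist forces
gaps of order $m^2|\Omega|^2$ across a hexagon of side $m$, so on average the
loss is negligible compared with the gain. Finally, the Fourier and Voronoi
ways of counting volume differ by a divergence. After a suitable convolution
its flux vanishes on every bundle, so passing from one count to the other costs
little.

\section{Parallel cylinders and the cross-sectional certificates}

We collect the results that solve the parallel problem. Let $n\in\{8,24\}$.

\begin{theorem}[\cite{V17,CKMRV17}]\label{thm:magic}
There is an admissible $f$ with $f(0)=\widehat f(0)=1$ such that every zero
$r\ge r_0$ of $f$ satisfies $r^2\in2\Z$. For $n=8$, the profile $\widehat f$ is
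real analytic on $\R$, and for $r>2$
\begin{equation}\label{eq:laplace}
 \widehat f(r)=\sin^2(\pi r^2/2)\int_0^\infty b(t)e^{-\pi r^2t}\dd t
 \qquad\text{with } b>0 .
\end{equation}
\end{theorem}

Since $\Lambda_n$ is self-dual, Poisson summation gives
$1\ge\sum_{\Lambda_n}f=\sum_{\Lambda_n}\widehat f\ge1$. Therefore
\begin{equation}\label{eq:poisson}
 f=\widehat f=0\ \text{ on }\Lambda_n\setminus\{0\},\qquad
 \sum_{\lambda\in\Lambda_n}f(y-\lambda)=1\ \text{ for all }y\in\R^n .
\end{equation}

\begin{theorem}[\cite{CKMRV22}]\label{thm:gauss}
For each $s>0$ there is a radial Schwartz function $f_s$ on $\R^n$ with
$f_s(r)\le e^{-sr^2}$, $\widehat f_s\ge0$, and
$\widehat f_s(0)-f_s(0)=\sum_{\lambda\in\Lambda_n\setminus\{0\}}e^{-s|\lambda|^2}$.
\end{theorem}

We also use the following classical facts \cite{CS99}. Up to isometry,
$\Lambda_n$ is the only even unimodular lattice in $\R^n$ with minimal distance
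at least $r_0$. Let $\RR$ be the set of the $240$ roots of $\Lambda_8$. The
Voronoi cell of $\Lambda_8$ has circumradius one, and its facets are centrally
symmetric about the points $\alpha/2$, $\alpha\in\RR$. Each root has scalar
product one with $56$ roots, and these span $\R^8$. Each lattice vector of
length two is a sum of two orthogonal roots in seven ways, and roots from
different pairs have scalar product one.

\section{Construction of the comparison kernel}

\begin{proposition}[Radial lift]\label{prop:lift}
Let $f$ be a radial Schwartz function on $\R^n$. There is a radial Schwartz
function $F$ on $\R^d$ with $\widehat F(\xi)=\widehat f(|\xi|)$. For every flat
$L$ and every $x\in\R^d$,
\begin{equation}\label{eq:marginal}
 \int_LF(x-y)\dd\HH^k(y)=f(\dist(x,L)).
\end{equation}
\end{proposition}

\begin{proof}
The profile $\widehat f$ is an even Schwartz function on $\R$. An even smooth
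function of $r$ is a smooth function of $r^2$, so
$\xi\mapsto\widehat f(|\xi|)$ is Schwartz on $\R^d$. Let $F$ be its inverse
transform. The function $y\mapsto\int_{\R^k}F(y,t)\dd t$ on $\R^n$ has Fourier
transform $\widehat F(\cdot,0)=\widehat f$, so it equals $f$. Rotation
invariance gives \eqref{eq:marginal}.
\end{proof}

\begin{remark}
The lift of the function in Theorem~\ref{thm:magic} is not admissible in
$\R^d$. Its integral over a flat is zero at distance $r_0$ from the origin and
negative at slightly larger distances. Hence it takes both signs outside
$B_{r_0}(0)$.
\end{remark}

\section{The sharp estimate, rigidity, and proofs for straight axes}

\subsection{The global comparison}
For a family $\LL$ of flats, set
\[
 I_f:=\sum_{L\ne L'}f(\dist(\cdot,L'))\,\HH^k\llcorner L .
\]

\begin{proposition}[Defect identity]\label{prop:identity}
Let $F$ be the lift of a nonzero $f$ with $\widehat f\ge0$. Let $\mu$ be
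translation bounded and $\rho=\M(\mu)$. Then
\begin{equation}\label{eq:spectral}
 S:=\M\bigl((F*\mu)\mu\bigr)-\widehat f(0)\rho^2
 \ \ge\ \|\widehat f\|_\infty^{-1}\,\M\bigl((F*\mu-\widehat f(0)\rho)^2\bigr)\ \ge\ 0 .
\end{equation}
If $\mu=\mu_\LL$, then
\begin{equation}\label{eq:identity}
 f(0)\rho-\widehat f(0)\rho^2=\M(-I_f)+S .
\end{equation}
\end{proposition}

\begin{proof}
Put $m=\mu-\rho$. Lemma~\ref{lem:mean} gives $S=\M((F*m)m)$. The kernel
$\|\widehat f\|_\infty F-F*F$ has nonnegative Fourier transform, so the same
lemma gives \eqref{eq:spectral}. By \eqref{eq:marginal} we have
$(F*\mu_\LL)\mu_\LL=f(0)\mu_\LL+I_f$, and \eqref{eq:identity} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
The lower bounds come from parallel packings.

\emph{Step 1: infinite cylinders.}
Let $\LL$ be the family of axes and $\mu=\mu_\LL$. The part of a cylinder lying
over a subset $Q$ of its axis has volume $\omega_n(r_0/2)^n\HH^k(Q)$. By
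disjointness, $\mu$ is translation bounded, with a bound independent of the
packing. By Lemma~\ref{lem:mean}, the union $A$ of the cylinders satisfies
$\M(\one_A)=\omega_n(r_0/2)^n\rho$. Choose $\M$ along balls that realize the
upper density. For admissible $f$ we have $I_f\le0$, so \eqref{eq:identity}
gives $\rho\le f(0)/\widehat f(0)$. Theorem~\ref{thm:magic} yields the two
exact values.

\emph{Step 2: finite cylinders.}
Take $f$ from Theorem~\ref{thm:magic} and rescale the radius to $r_0/2$. We may
assume that $\ell$ is large. In the axis $L_j$ of the $j$-th cylinder, let
$Q_j$ be the concentric cube of side $\ell-r_0$, with relative boundary
$\partial Q_j$. The open $(r_0/2)$-neighbourhood of $Q_j$ lies in the cylinder,
so the cubes are at mutual distances at least $r_0$. Put
$\mu_j=\HH^k\llcorner Q_j$ and $\mu=\sum\mu_j$. We claim that, for $x\in Q_i$,
\begin{equation}\label{eq:finite}
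 F*\mu_j(x)\le\delta_{ij}+C\bigl(1+\dist(x,\partial Q_j)\bigr)^{-d-2}.
\end{equation}
If the projection of $x$ on $L_j$ lies in $Q_j$, then
$f(\dist(x,L_j))\le\delta_{ij}$. In this case every point of
$L_j\setminus Q_j$ is at distance at least $\dist(x,\partial Q_j)$ from $x$.
Otherwise every point of $Q_j$ is at least that far from $x$. In both cases
\eqref{eq:finite} follows from \eqref{eq:marginal} and the decay of $F$.

Let $\sigma_j$ be the restriction of $\mu_j$ to the points within distance one
of $\partial Q_j$. The last term of \eqref{eq:finite} is at most
$C\int(1+|x-y|)^{-d-2}\dd\sigma_j(y)$, and $\M(\sum\sigma_j)\le C\rho/\ell$.
Lemma~\ref{lem:mean} and \eqref{eq:spectral} give $\rho^2\le\rho+C\rho/\ell$.
The density of the packing is $\Delta_n\rho\,(\ell/(\ell-r_0))^k$, which is at
most $\Delta_n+C/\ell$.
\end{proof}

\subsection{Rigidity of zero defect}
From now on $n\in\{8,24\}$, the function $f$ is that of
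Theorem~\ref{thm:magic}, and $F$ is its lift.

\begin{lemma}[Zero defect implies a bundle]\label{lem:rigid}
If the axes $\LL$ of a cylinder packing satisfy $F*\mu_\LL\equiv1$, they form a
bundle.
\end{lemma}

\begin{proof}
For $x\in L\in\LL$ we have $\sum_{L'\ne L}f(\dist(x,L'))=0$, and every term is
nonpositive. Hence $\dist(x,L')^2\in2\Z$. By continuity this distance is
constant on $L$, so $L'$ is parallel to $L$. After a rigid motion the axes are
therefore $P\times\R^k$, where $0\in P\subset\R^n$ and all squared distances in
$P$ are even integers. Moreover $\M(\mu_\LL)=1$ for every mean.

We now follow \cite[Section 8]{CE03}. The set $P$ spans $\R^n$ and generates an
even lattice $\Lambda'$, whose covolume is at least one. Since $P$ has density
one, $\Lambda'$ is unimodular and $\Lambda'\setminus P$ has density zero. Thus
each vector of $\Lambda'$ is a difference of two points of $P$, and each
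nonzero one has length at least $r_0$. So $\Lambda'$ is isometric to
$\Lambda_n$. At a point $y\in\Lambda'\setminus P$, \eqref{eq:poisson} would give
$F*\mu_\LL(y,0)=\sum_{p\in P}f(y-p)=0$. Hence $P=\Lambda'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
For a mean along any subsequence of the given balls we have $\rho=1$. Then
\eqref{eq:identity} gives $S=0$, and \eqref{eq:spectral} gives
$\M((F*\mu-1)^2)=0$. In the periodic case $F*\mu\equiv1$ by continuity, and
Lemma~\ref{lem:rigid} applies.

In general, we claim that there are $R,c>0$ such that
$\int_{B_R(z)}(F*\mu-1)^2\ge c$ whenever no bundle is $\eps$-close to the axes
in $B_r(z)$. If not, take counterexamples with $z=0$, $R\to\infty$ and $c\to0$.
A fixed ball meets boundedly many axes, so a subsequence converges locally to a
cylinder packing. The potentials converge locally uniformly, and the limit has
$F*\mu\equiv1$. It is a bundle, which is a contradiction. By the claim and
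Lemma~\ref{lem:mean}, the exceptional set has mean zero along every
subsequence.
\end{proof}

\subsection{Proof of universal optimality}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
By scaling we may assume $\rho=1$. Let $p_s(r)=e^{-sr^2}$, and take a mean
along radii that realize $E_{p_s}(\LL)$. Extending the inner integrals to the
whole flats changes the double sum by $O(R^{d-1})$. We apply
Theorem~\ref{thm:gauss}, and \eqref{eq:identity} with $f_s$ in place of $f$:
\[
 (s/\pi)^{k/2}E_{p_s}(\LL)=\M(I_{p_s})\ge\M(I_{f_s})\ge\widehat f_s(0)-f_s(0)
 =\sum_{\lambda\in\Lambda_n\setminus\{0\}}e^{-s|\lambda|^2}.
\]
By Bernstein's theorem, $p=\int p_s\dd\nu(s)$ for a positive measure $\nu$ on
$[0,\infty)$. An atom at $0$ makes $E_p(\LL)$ infinite. Otherwise Fatou's lemma
gives
\[
 E_p(\LL)\ge\sum_{\lambda\in\Lambda_n\setminus\{0\}}
 \int_{\R^k}p\bigl(\sqrt{|\lambda|^2+|t|^2}\bigr)\dd t
 \ge E_p(\Lambda_n\times\R^k).\qedhere
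\]
\end{proof}

\section{Curved axes in dimension nine}

\subsection{Regular points}
Let $n=8$, $k=1$ and $\Lambda=\Lambda_8$. We rescale $\Gamma$ so that the
normal discs have radius $1/\sqrt2$, and let $\kappa$ be a small bound for its
curvature. Write $\mu=\HH^1\llcorner\Gamma$, and let $N_x$ and $\mathbf k(x)$
be the normal space and the curvature vector at $x$. The map $(x,y)\mapsto x+y$
on the normal bundle has Jacobian $1-\mathbf k(x)\cdot y$. Hence the tube over
an arc has volume $\Delta_8$ times the length of the arc. So $\mu$ is uniformly
translation bounded, and we must prove that $\M(\mu)\le1$ for every mean.

Two points of $\Gamma$ at distance less than $\sqrt2$ lie on a common arc of
length at most four. Indeed, their midpoint belongs to a normal disc based
within arclength two of each of them, and these discs must coincide. This
\emph{separation} has two consequences.
\begin{itemize}
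\item If $\Gamma$ is $\eps$-close to a bundle in a ball, with $\eps$ small,
then away from the boundary it has exactly one arc along each line. This arc is
a graph of $C^1$ norm $O(\eps+\kappa)$.
\item Any sequence of such sets with $\kappa\to0$ has a subsequence converging
locally in $C^1$ to the axes of a cylinder packing.
\end{itemize}

We use parameters $\kappa\le\delta\le\eta$, where $\eta$ is a small absolute
constant. The constants $c,C$ do not depend on $\kappa$, $\delta$ or $\Gamma$.
A point $x\in\Gamma$ is \emph{disordered} if no bundle is $\eta$-close to
$\Gamma$ in $B_{20}(x)$. It is \emph{tilted} if the tangent at some point of
$\Gamma\cap B_5(x)$ makes an angle larger than $\delta$ with the tangent at
$x$. Let $X_0$ be the set of points within arclength one of a disordered point.
Let $X\supset X_0$ be the set of points within arclength one of a disordered or
tilted point. Points of $\Gamma\setminus X$ are \emph{regular}.

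At a regular point $x$ we use coordinates $N_x\times\R\cong\R^8\times\R$
centred at $x$. The nearby arcs are graphs
$\Gamma_\lambda=\{(p_\lambda(t),t)\}$ labelled by $\lambda\in\Lambda$. We write
\[
 p_\lambda:=p_\lambda(0)=\lambda+w_\lambda,\qquad v_\lambda:=\dot p_\lambda(0),
\]
so that $w_0=v_0=0$ and $|w_\lambda|\le C\eta$. Rotate $N_x$ to minimize the
first of the quantities
\[
 h(x):=\Bigl(\sum_{\alpha\in\RR}|w_\alpha|^2\Bigr)^{1/2},\qquad
 a(x):=\sum_{|\lambda|\le2}|v_\lambda|^2\le C\delta^2 .
\]
On $X$ set $h=1$ and $a=0$. All errors will be compared with
\[
 \beta:=\M(h\mu).
\]

Let $y\in N_x$ and $\zeta=y-p_\lambda$, with $|\zeta|\le4$. The function
$|y-p_\lambda(t)|^2+t^2$ has derivative $-2\zeta\cdot v_\lambda$ at $0$ and
second derivative $2+o(1)$ on $[-4,4]$. Here $o(1)$ tends to zero with the
slope and the curvature of the arc. Its minimum point $t_*$ and its minimum
value therefore satisfy
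\begin{equation}\label{eq:dist}
 t_*=(1+o(1))\,\zeta\cdot v_\lambda,\qquad
 \dist(y,\Gamma_\lambda)^2=|\zeta|^2-(1+o(1))(\zeta\cdot v_\lambda)^2 .
\end{equation}

\subsection{Local rigidity and Voronoi slices}
A \emph{contact} is a pair $\lambda,\lambda'\in\Lambda$ with
$\lambda-\lambda'\in\RR$. For a contact we put
$\ell_{\lambda\lambda'}(w):=(\lambda-\lambda')\cdot(w_\lambda-w_{\lambda'})$.
The \emph{star} of $\lambda$ is $\lambda+(\RR\cup\{0\})$. Let $P_m$ be the union
of the stars of the lattice points with $|\lambda|\le2m$. The case $m=0$ of the
next lemma is known \cite{CJKT11}.

\begin{lemma}[Infinitesimal rigidity]\label{lem:flex}
If $w\colon P_m\to\R^8$ and $w_0=0$, there is a skew matrix $\Omega$ with
$\max|w_\lambda-\Omega\lambda|\le C_m\max|\ell_{\lambda\lambda'}(w)|$, where the
last maximum is over the contacts in $P_m$.
\end{lemma}

\begin{proof}
By linear algebra we may assume that all $\ell_{\lambda\lambda'}(w)$ vanish.
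For two roots put $q(\alpha,\alpha')=\alpha\cdot w_{\alpha'}+\alpha'\cdot w_\alpha$.
Then $q(\alpha,\alpha')=0$ if $\alpha\cdot\alpha'\in\{1,2\}$. On a regular
hexagon of roots, this says that the component of $w$ in the plane of the
hexagon is an infinitesimal rotation. So $q$ also vanishes when
$\alpha\cdot\alpha'\in\{-1,-2\}$.

Let $\alpha+\alpha'=\gamma+\gamma'$ for two different orthogonal pairs.
Expanding
$(\alpha+\alpha'-\gamma-\gamma')\cdot(w_\alpha+w_{\alpha'}-w_\gamma-w_{\gamma'})=0$
gives $q(\alpha,\alpha')=-q(\gamma,\gamma')$. Using three such pairs we get
$q(\alpha,\alpha')=0$. Thus $q\equiv0$. Define $\Omega$ by
$\Omega\alpha_i=w_{\alpha_i}$ on a basis of roots. Then $\Omega$ is skew, and
$q(\alpha_i,\alpha)=0$ gives $w_\alpha=\Omega\alpha$ for every root.

So $w$ is an infinitesimal rigid motion on each star. The two stars of a
contact share an affinely spanning set, so their motions agree. Finally, the
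lattice points of a centred ball are connected by contacts, because the roots
cut out the Voronoi cell.
\end{proof}

Let $U=\{\dist(\cdot,\Gamma)<2\}$, and let $\Pi\colon U\to\Gamma$ be the nearest
point map, defined almost everywhere. By the area formula, $\Pi$ pushes
Lebesgue measure on $U$ forward to $V\mu$, where
\[
 V(x)=\int_{D_x}(1-\mathbf k(x)\cdot y)\dd y,\qquad
 D_x=\{y\in N_x:\dist(x+y,\Gamma)=|y|<2\}.
\]

\begin{lemma}[Volume of a regular slice]\label{lem:slice}
At regular points, $V\ge1+c_1h-Ca$ with $c_1>0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the gaps control $h$.}
Separation gives $\ell_{\lambda\lambda'}(w)\ge-h^2$ for each contact in $P_0$.
The $56$ roots in contact with $\alpha$ sum to $28\alpha$, so the sum of the
$\ell_{\lambda\lambda'}(w)$ over these contacts is
$29\sum_\RR\alpha\cdot w_\alpha$. By the choice of the rotation, $w$ is
orthogonal on $\RR$ to all infinitesimal rotations. Lemma~\ref{lem:flex} gives
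$h\le C\sum\alpha\cdot w_\alpha+Ch^2$. Since $h\le C\eta$, we obtain
$\sum\alpha\cdot w_\alpha\ge ch$.

\emph{Step 2: the first shell.}
Put $\eps=h+a$. By \eqref{eq:dist}, the points of the polytope
\[
 Q=\{y:|y|^2\le|y-p_\alpha|^2-Ca\ \text{ for all }\alpha\in\RR\}
\]
are at least as close to $x$ as to each $\Gamma_\alpha$. Its facet hyperplanes
are $O(\eps)$-perturbations of those of the Voronoi cell $Q_0$ of $\Lambda$.
The change of volume is the sum over the facets of the integral of the normal
displacement, up to an error $O(\eps^2)$ from the $C\eps$-neighbourhood of the
ridges. On the facet of $\alpha$ this displacement is
$(\alpha-y)\cdot w_\alpha/\sqrt2+O(h^2+a)$. The facets are congruent and have
centroids $\alpha/2$, so
\[
 |Q|=1+c\sum_{\alpha\in\RR}\alpha\cdot w_\alpha+O(h^2+a),\qquad
 \int_Qy\dd y=O(\eps).
\]

\emph{Step 3: the other arcs.}
Since $|y|\le1+O(\eps)$ on $Q$, only the arcs with $|\lambda|=2$ can remove
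points from $Q$. Write such a $\lambda$ as $\alpha+\alpha'$ with orthogonal
roots. The point $p_\lambda$ is at distance at least $\sqrt2$ from $p_\alpha$
and $p_{\alpha'}$, so the parallelogram law gives
$|p_\lambda-\lambda/2|^2\ge1-Ch$. On $Q_0$ the linear function $y\cdot\lambda$
is maximal only at the vertex $\lambda/2$. Hence, for $y=\lambda/2+\zeta\in Q$
and $\eta$ small, $-\zeta\cdot p_\lambda\ge c|\zeta|-C\eps$. It follows that
\[
 \dist(y,\Gamma_\lambda)^2-|y|^2
 \ge|p_\lambda-\lambda/2|^2-1-2\zeta\cdot p_\lambda-Ca\ge2c|\zeta|-C\eps .
\]
Thus $|Q\setminus D_x|=O(\eps^8)$. The three steps give
$V\ge1+ch-C(h^2+\kappa h+a)$, which proves the lemma for small $\eta$.
\end{proof}

\subsection{Propagation of order and the cost of twisting}
We use the following observation twice.
\begin{itemize}
\item[$(*)$] If two bundles are $\eps$-close in $B_{10}(y)$, with $\eps$ small,
then they differ by a rigid motion that displaces $B_1(y)$ by $O(\eps)$.
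\end{itemize}
To see this, match a line near $y$, and eight neighbours forming a basis of
roots, with the lines close to them. The two Gram matrices are integral and
differ by $O(\eps)$, so they are equal.

\begin{lemma}[Propagation]\label{lem:prop}
Let $x\in\Gamma$, $r\ge30$ and $\eps=\delta+\int_{B_{Cr}(x)}h\dd\mu$. If
$r^2\eps\le c$, then $\Gamma$ is $Cr^2\eps$-close to a bundle in $B_r(x)$.
\end{lemma}

\begin{proof}
Each point of $X$ lies on a unit arc contained in $X$. So all points of
$\Gamma$ well inside $B_{Cr}(x)$ are regular, and each unit arc there contains
a point where $h\le\eps$. Given such a $y\in\Gamma$, choose a point of this kind
within arclength one, and let $Z_y$ be the bundle $\Lambda\times\R$ in its
coordinates. Then $Z_y$ is $C\eta$-close to $\Gamma$ in $B_{15}(y)$. The lines
of its central star are $C\eps$-close to the corresponding arcs there, because
their slopes and curvatures are $O(\delta)$.

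Suppose that $y'$ lies on the same arc as $y$ or on one of its $240$
neighbours, with $|y-y'|\le2$. By $(*)$, a rigid motion within $O(\eta)$ of the
identity takes $Z_y$ to $Z_{y'}$. It moves the lines common to the two central
stars by $O(\eps)$, and these lines affinely span $\R^9$. After composition
with a translation along the lines, it is therefore within $O(\eps)$ of the
identity near $y$.

A point $z\in Z_x\cap B_{r+1}(x)$ can be reached from the central line by
$O(r)$ steps, each of which is a root or a step of length at most one along a
line. Follow these steps by points $y_i\in\Gamma$. By induction, $Z_{y_i}$
differs from $Z_x$ by a rotation of size $O(i\eps)$, and by a displacement
$O(i^2\eps)$ near $y_i$. So $z$ is within $Cr^2\eps$ of $\Gamma$. Near $z$ the
set $\Gamma$ has just one arc along each line of the last $Z_{y_i}$. Since the
covering radius of $\Lambda$ is one, it has no further arcs in $B_r(x)$.
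\end{proof}

\begin{lemma}[Twisting opens gaps]\label{lem:twist}
For each $\tau>0$, if $\delta$ is small enough then $\M(a\mu)\le\tau\beta$.
\end{lemma}

\begin{proof}
Fix an integer $m\ge1$ and a small $\eps\ge\delta$. Let $Y$ be the set of
regular points $x$ such that $\Gamma$ is $\eps$-close to a bundle in
$B_{2m+30}(x)$. In this proof $o(1)$ refers to $\eps\to0$ with $m$ fixed.

\emph{Step 1: the slopes form a twist.}
For $x\in Y$, define $p_\lambda,w_\lambda,v_\lambda$ for all $\lambda\in P_m$,
now rotating $N_x$ to minimize $\sum_{P_m}|w_\lambda|^2$. For a contact put
\[
 g_{\lambda\lambda'}(t):=\dist\bigl((p_\lambda(t),t),\Gamma_{\lambda'}\bigr)^2-2\ge0 .
\]
Let $g=\max g_{\lambda\lambda'}(0)$ and $v=\max|v_\lambda|$. On $[-1,1]$ the
function $g_{\lambda\lambda'}$ and its second derivative are $o(1)$. As it is
nonnegative, Taylor's formula gives
$\dot g_{\lambda\lambda'}(0)=o(\sqrt g)$. On the other hand, \eqref{eq:dist}
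gives
\[
 \dot g_{\lambda\lambda'}(0)=2\bigl(p_\lambda-p_{\lambda'}(t_*)\bigr)\cdot v_\lambda-2t_*
 =2(\lambda-\lambda')\cdot(v_\lambda-v_{\lambda'})+o(v).
\]
We apply Lemma~\ref{lem:flex} to the slopes and absorb $o(v)$. This yields a
skew $\Omega$ with
\begin{equation}\label{eq:slopes}
 v_\lambda=\Omega\lambda+o(\sqrt g+|\Omega|).
\end{equation}

\emph{Step 2: a large hexagon.}
By \eqref{eq:dist} and \eqref{eq:slopes}, each contact satisfies
\[
 2\ell_{\lambda\lambda'}(w)+|w_\lambda-w_{\lambda'}|^2=|p_\lambda-p_{\lambda'}|^2-2
 =g_{\lambda\lambda'}(0)+(\lambda\cdot\Omega\lambda')^2+o(g+|\Omega|^2).
\]
Since $w=o(1)$, Lemma~\ref{lem:flex} gives $|w_\lambda|\le C_m(g+|\Omega|^2)$.
So the term $|w_\lambda-w_{\lambda'}|^2$ can be absorbed in the error.

Let $\alpha_1,\dots,\alpha_6$ be a regular hexagon of roots, and consider the
hexagon with vertices $m\alpha_i$. Each of its six sides and six spokes consists
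of $m$ contacts. Telescoping and using
$\alpha_{i-1}+\alpha_{i+1}=\alpha_i$, we find
\[
 \sum_{\rm sides}\ell_{\lambda\lambda'}(w)=\sum_i\alpha_i\cdot w_{m\alpha_i}
 =\sum_{\rm spokes}\ell_{\lambda\lambda'}(w).
\]
The number $(\lambda\cdot\Omega\lambda')^2$ is zero on the spokes and equals
$m^2(\alpha_1\cdot\Omega\alpha_2)^2$ on the sides. The gaps on the sides are
nonnegative, so
\[
 6m^3(\alpha_1\cdot\Omega\alpha_2)^2\le\sum_{\rm spokes}g_{\lambda\lambda'}(0)+o(g+|\Omega|^2).
\]
Summed over all hexagons, the left side is at least $cm^3|\Omega|^2$. The
definition of $h$ at the point $p_\lambda\in\Gamma$ gives
$g_{\lambda\lambda'}(0)\le Ch(p_\lambda)$. With \eqref{eq:slopes} we obtain
\begin{equation}\label{eq:twist}
 a(x)\le\frac C{m^3}\sum_{j=0}^{m-1}\sum_{\alpha\in\RR}h(p_{j\alpha})
 +o(1)\sum_{\lambda\in P_m}h(p_\lambda),
\end{equation}
where $C$ does not depend on $m$.

\emph{Step 3: averaging.}
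Locally, $x\mapsto p_\lambda$ is a map between two arcs with derivative
$1+o(1)$. Fix $j$ and $y\in\Gamma$. By $(*)$, the bundles attached to all points
$x\in Y$ with $y=p_{j\alpha}$ for some root $\alpha$ agree up to $o(1)$ in
$B_{2m}(y)$. So these points $x$ lie on at most $240$ short arcs. Each of these
arcs has at most one point whose normal hyperplane contains $y$. By the area
formula and Lemma~\ref{lem:mean}, the sum $\sum_\alpha h(p_{j\alpha})$ has mean
at most $C\beta$ with respect to $\one_Y\mu$. In the same way the last sum in
\eqref{eq:twist} has mean at most $C_m\beta$.

Finally, let $\delta$ be small in terms of $m$ and $\eps$. By
Lemma~\ref{lem:prop}, a regular point $x\notin Y$ satisfies
$\int_{B_{Cm}(x)}h\dd\mu\ge c_{m,\eps}$. The restriction of $\mu$ to these
points thus has mean at most $C_{m,\eps}\beta$. Hence
\[
 \M(a\mu)\le\bigl(Cm^{-2}+o(1)+C_{m,\eps}\delta^2\bigr)\beta .
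\]
We choose $m$, then $\eps$, then $\delta$.
\end{proof}

\subsection{The lifted certificate near irregular points}
By Proposition~\ref{prop:root} in the Appendix, $F=G*G$ for a radial Schwartz
function $G$ with $\widehat G(0)=1$. Put $\Phi=G*\mu$.

\begin{lemma}[Cost of irregular points]\label{lem:bad}
There are $R_1,c_2>0$, independent of $\delta$, such that for $\kappa$ small in
terms of $\delta$
\[
 \M\bigl(\one_{\{\dist(\cdot,X)<R_1\}}(\Phi-1)^2\bigr)\ge c_2\M(\one_X\mu).
\]
Moreover $F*\mu\le1+\omega(\kappa)$ on $\Gamma$, where $\omega(\kappa)\to0$ as
$\kappa\to0$.
\end{lemma}

\begin{proof}
The last assertion follows by compactness, since $F*\mu\le1$ on the axes of a
cylinder packing. Next, there are $R_1,c>0$ such that
$\int_{B_{R_1}(x)}(\Phi-1)^2\ge c$ for all $x\in X_0$ when $\kappa$ is small.
Otherwise a sequence of sets, centred at disordered points, would converge to a
cylinder packing with $\Phi\equiv1$. Then $F*\mu=G*\Phi\equiv1$, and the limit
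is a bundle by Lemma~\ref{lem:rigid}, which is impossible. By
Lemma~\ref{lem:mean}, it remains to show that
$\M(\one_X\mu)\le C\M(\one_{X_0}\mu)$.

Let $x$ be tilted, with an angle $\vartheta>\delta$ between the tangents at $x$
and at $y\in\Gamma\cap B_5(x)$. Put $t_0=12/\sin\vartheta$. Along the tangent
line at $x$, the distance to the tangent line at $y$ is
$\sin\vartheta$-Lipschitz. It is less than $5$ at time $0$ and at least $7$ at
time $t_0$. So it spends a time at least $t_0/240$ in $[5.55,5.6]$, an interval
strictly between $\sqrt{30}$ and $\sqrt{32}$. For $\kappa$ small in terms of
$\delta$, the two arcs follow their tangent lines to within $\eta$ over these
lengths. Squared distances between lines of a bundle are even integers, so the
corresponding points of $\Gamma$ are disordered.

Thus each point of $X$ is the centre of an arc, of length at most $C/\delta$,
in which $X_0$ has relative measure at least $c$. The Vitali covering lemma on
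each component gives $\mu(X\cap B_R(z))\le C\mu(X_0\cap B_{R+C/\delta}(z))$, as
required.
\end{proof}

\subsection{Gluing the two estimates}
Consider the signed measures
\[
 e_1=(\Phi-1)^2+(1-F*\mu)\mu,\qquad e_2=\one_{U^c}+(V-1)\mu .
\]
Lemma~\ref{lem:mean} gives $\M(e_2)=1-\M(\mu)$. Let
\[
 \dd T(y,x)=G(y-x)(\Phi(y)-2)\dd y\dd\mu(x)+\one_U(y)\dd y\dd\delta_{\Pi(y)}(x).
\]
The marginals of $T$ are $\Phi(\Phi-2)+\one_U$ and $(F*\mu-2+V)\mu$. Their
difference is $e_1-e_2$. Consequently
\begin{equation}\label{eq:div}
 G*(e_1-e_2)=-\operatorname{div}J,\qquad
 J(z):=\iint(y-x)\int_0^1G\bigl(z-x-t(y-x)\bigr)\dd t\dd T(y,x).
\end{equation}
The field $J$ is smooth, and $|J|\le C$.

\begin{lemma}[The flux is controlled by the defect]\label{lem:flux}
For $r\ge30$, $N\ge1$ and $z\in\R^9$,
\[
 |J(z)|\le C_Nr^{-N}+Cr^2\Bigl(\delta+\int_{B_{Cr}(z)}h\dd\mu\Bigr).
\]
\end{lemma}

\begin{proof}
For $\Gamma=\Lambda\times\R$, the field $J$ is the convolution of $G$ with a
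vector measure invariant under $\Lambda\times\R$. By \eqref{eq:poisson},
$\widehat G$ vanishes on $(\Lambda\setminus\{0\})\times\{0\}$, so $J$ is
constant. It is also odd. Hence $J\equiv0$ for every bundle.

In general, the pairs with $x$ or $y$ outside $B_r(z)$ contribute $O(r^{-N})$
to $J(z)$, by the rapid decay of $G$. So we may assume that $\Gamma$ meets
$B_r(z)$. Let $\eps$ be the last term in the statement. Since $|J|\le C$, we
may assume that $\eps$ is small. By Lemma~\ref{lem:prop}, with suitable
constants, $\Gamma$ consists in $B_{3r}(z)$ of graphs of $C^1$ norm at most
$\eps$ over the lines of a bundle.

We replace $\Gamma$ by this bundle in \eqref{eq:div}. Points and length
elements change by $O(\eps)$, and $\Phi$ changes by $O(\eps+r^{-N})$ in
$B_r(z)$. This ball lies in $U$. The map $\Pi$ changes there by $O(\eps)$,
except within $O(\eps)$ of the boundaries of the Voronoi prisms, a set of volume
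$O(\eps)$ in each unit ball. The weights in \eqref{eq:div} and their
derivatives decay rapidly, so $J(z)$ changes by $O(\eps+r^{-N})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
Let $\theta=\min\{1/8,c_2/12\}$, and let $R=r^{12}$ with $r$ large. Define
\[
 \chi_0=(1-2\theta)\bigl(1+\dist(\cdot,X)/R\bigr)^{-11},\qquad \chi=G*\chi_0 ,
\]
with $\chi_0=0$ if $X$ is empty. We have
$|\chi_0(z')-\chi_0(z)|\le CR^{-1}\chi_0(z)|z-z'|(1+|z-z'|)^{10}$. Therefore
$|\nabla\chi_0|+|\chi-\chi_0|\le C\chi_0/R$. For large $r$ this implies
\[
 0\le\chi\le1-\theta,\qquad \chi\ge1-3\theta\ \text{ on }X,\qquad
 \chi\ge\tfrac12\ \text{ on }\{\dist(\cdot,X)<R_1\}.
\]
Each point of $X$ lies on a unit arc in $X$, so
$\chi_0(z)\le C\int_X(1+|z-x|/R)^{-11}\dd\mu(x)$. Hence
$\M(\chi_0)+\M(\chi\mu)\le CR^9\beta$.

By Lemma~\ref{lem:mean}, \eqref{eq:div} and the divergence theorem,
$\M(\chi(e_1-e_2))=\M(\nabla\chi_0\cdot J)$. This gives the exact identity
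\begin{equation}\label{eq:glue}
 1-\M(\mu)=\M(\chi e_1)+\M((1-\chi)e_2)-\M(\nabla\chi_0\cdot J).
\end{equation}
We estimate the first term by Lemma~\ref{lem:bad}. For the second we use
Lemma~\ref{lem:slice} off $X$, and $V\ge0$ on $X$. For the third we use
Lemma~\ref{lem:flux} with $N=109$. The results are
\begin{align*}
 \M(\chi e_1)&\ge\tfrac12c_2\M(\one_X\mu)-C\omega(\kappa)R^9\beta,\\
 \M((1-\chi)e_2)&\ge\theta c_1\M(\one_{\Gamma\setminus X}h\mu)-C\M(a\mu)-3\theta\M(\one_X\mu),\\
 |\M(\nabla\chi_0\cdot J)|&\le C\bigl(r^{-109}+r^2\delta\bigr)R^9\beta+Cr^{11}R^{-1}\beta .
\end{align*}
With $c_3=\min\{c_2/4,\theta c_1\}$, identity \eqref{eq:glue} yields
\[
 1-\M(\mu)\ge\bigl(c_3-Cr^{-1}-Cr^{110}\delta-Cr^{108}\omega(\kappa)\bigr)\beta-C\M(a\mu).
\]
We fix $r$ large, then $\delta$ small using Lemma~\ref{lem:twist}, and finally
$\kappa$ small. None of these choices depends on $\Gamma$ or on $\M$. We
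conclude that $1-\M(\mu)\ge c_3\beta/2\ge0$.
\end{proof}

\appendix
\section{A smooth square root of the certificate}

\begin{proposition}\label{prop:root}
For $n=8$, the lift $F$ of the function in Theorem~\ref{thm:magic} equals $G*G$
for a radial Schwartz function $G$ with $\widehat G(0)=1$.
\end{proposition}

\begin{proof}
The profile $\widehat f$ is even, real analytic and nonnegative, so its zeros
have even order. Hence $\widehat f=\psi^2$, where $\psi$ is even and real
analytic and $\psi(0)=1$. It suffices to show that $\psi$ is Schwartz, since we
can then set $\widehat G(\xi)=\psi(|\xi|)$.

Put $W(u)=\int_0^\infty b(t)e^{-\pi ut}\dd t$. By \eqref{eq:laplace},
$\psi(r)=\pm\sin(\pi r^2/2)W(r^2)^{1/2}$ for $r>2$. The function $W$ is
positive and decreasing, and equals $\widehat f(\sqrt u)$ at odd integers
$u\ge5$. So it decays faster than any power. For $u\ge5$ and $0<\eps<1$,
H\"older's inequality gives
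\[
 |W^{(j)}(u)|\le W(u)^{1-\eps}\Bigl(\int_0^\infty(\pi t)^{j/\eps}b(t)e^{-5\pi t}\dd t\Bigr)^\eps
 =C_{j,\eps}W(u)^{1-\eps}.
\]
The $q$-th derivative of $W^{1/2}$ is a linear combination of terms
$W^{1/2}\prod_iW^{(j_i)}/W$, each with at most $q$ quotients. With
$\eps=1/(4q)$, it is $O(W^{1/4})$. So all derivatives of $\psi$ decay rapidly.
\end{proof}

\end{document}
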